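\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\en}{\mathsf e}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

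\title[Blow-up below the Lions exponent]
{Blow-up for the forced hyperdissipative Navier--Stokes system below the Lions exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha\in(1,\frac54)$ we construct a smooth force for which the solution of the Navier--Stokes equations in $\RR^3$ with dissipation $(-\Delta)^\alpha$, starting from rest, becomes unbounded in finite time. The exponent $\frac54$ in the global regularity theorem of Lions is therefore optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\alpha>1$. This paper is about classical solutions of the hyperdissipative Navier--Stokes system in $\RR^3$,
\begin{equation}\label{e:NS}
\left\{
\begin{array}{l}
\partial_t u+(u\cdot\nabla)u+\nabla p=-(-\Delta)^\alpha u+f\\[4pt]
\operatorname{div}u=0\,.
\end{array}\right.
\end{equation}
We write $H^\infty=\bigcap_kH^k(\RR^3)$. We take initial data in $H^\infty$ and forces in $C^\infty([0,\infty);H^\infty)$, and we call a solution \emph{classical} on $[0,T)$ if it belongs to $C^\infty([0,T);H^\infty)$. Classical solutions are unique and exist for a short time. By a theorem which goes back to Lions \cite{Lions}, they are global when $\alpha\ge\frac54$, the range in which the energy is critical or subcritical. The dissipation can be weakened by logarithmic factors, see \cite{Tao1,BMR}.

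\medskip

In the range
\begin{equation}\label{e:range}
1<\alpha<\tfrac54
\end{equation}
only partial results are available. For $f=0$, after work of Katz and Pavlovi\'c \cite{KP}, Colombo, De Lellis and Massaccesi \cite{CDM} extended the theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}: the singular set of a suitable weak solution is $\mathcal P^{5-4\alpha}$-null (see also \cite{Oz}). They deduced that a given smooth datum has a global classical solution if $\alpha$ is close enough to $\frac54$, depending on the datum (see also \cite{CH}). Whether singularities do occur in the range \eqref{e:range} was left open. The exponent $\frac54$ is known to be the threshold for the uniqueness of weak solutions \cite{LT,BCV}, and for that of Leray--Hopf solutions with a singular force \cite{KMS}. Tao \cite{Tao2} proved blow-up for an equation with an averaged nonlinearity.

\medskip

Singularities have recently been found for weaker dissipation. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} treated small $\alpha$ with a force of finite regularity. In September 2026 OpenAI \cite{OAI} constructed a singularity for $\alpha=1$ with a smooth force, and Lei and Ren gave an exposition \cite{LR1,LR2} and a simplified proof \cite{LR3}. Alp\"oge and Buckmaster have announced a computer-assisted, discretely self-similar singularity for $\alpha=1$ and $f=0$, as reported in \cite{LR3}. In these examples with $\alpha=1$ the blow-up rate of the velocity is equal or very close to $(T-t)^{-1/2}$. The scale invariant rate for \eqref{e:NS} is instead $(T-t)^{-1+\frac1{2\alpha}}$. As $\alpha\uparrow\frac54$ it tends to $(T-t)^{-3/5}$, the rate at which a fixed amount of energy collapses to a point. To reach the Lions exponent one thus needs a collapse which loses almost no energy.

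\subsection{The optimality of the Lions exponent}
We show that such a collapse exists.

\begin{theorem}\label{t:main}
Let $\alpha\in(1,\frac54)$. There are a divergence-free force $f\in C_c^\infty((0,\infty);H^\infty)$ and a classical solution $u$ of \eqref{e:NS} on $[0,1)$, with $u(\cdot,0)=0$, such that
\[
C^{-1}(1-t)^{-3/5}\le\|u(\cdot,t)\|_{L^\infty}\le C(1-t)^{-3/5}\qquad\text{for $t$ close to $1$.}
\]
The velocity is unbounded in every neighborhood of the point $(x,t)=(0,1)$.
\end{theorem}

The energy of $u$ stays bounded, by the energy identity. The force vanishes to infinite order at $t=1$. Hence, starting from $u(\cdot,t_0)$ with $t_0$ close to $1$, we also get blow-up with a force which is as small as we like in any given norm $C^j_tH^k_x$. Together with the theorem of Lions we obtain the following.

\begin{corol}\label{c:sharp}
Let $\alpha>1$. The system \eqref{e:NS} has a global classical solution for every divergence-free datum in $H^\infty$ and every $f\in C^\infty([0,\infty);H^\infty)$ if and only if $\alpha\ge\frac54$.
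\end{corol}

To our knowledge, blow-up with a smooth force was not known for any $\alpha>1$. Two limitations should be kept in mind. The force is essential in our argument, and we prove nothing about the case $f=0$. Moreover our force, unlike the one in \cite{OAI}, is not claimed to have compact support in space.

\subsection{Profiles and pulses}
The general strategy is that of \cite{OAI}. The leading part of $u$ is a slender axisymmetric vortex which solves the equations up to the divergence of a stress. The stress is then supplied by short waves (``pulses''), which grow from negligible size by a centrifugal instability (cf. \cite{LS,CC}) and are later destroyed by viscosity. From \cite{OAI} we take the similarity variables, the cone of stresses which pulses can produce, the principle of the pulses, and the use of radial oscillations to relax the cone condition. Our proof does not rely on the results of \cite{OAI,LR1,LR2,LR3}, and it differs from theirs in two main respects.

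The first is the vortex. At time $\tau$ before the singularity it has length $\tau^{2/5}$, radius $\tau^a$ and velocity $\tau^{-3/5}$. Its energy $\tau^{2a-4/5}$ decreases if $a>\frac25$, and viscosity is negligible on it if $2\alpha a<1$. The two conditions are compatible exactly when $\alpha<\frac54$. Pulses always dissipate energy, and very little is available when $a$ is close to $\frac25$. The key observation is that, where the vortex is centrifugally \emph{stable}, the relaxed cone is a whole half-plane, so that momentum can be transferred at almost no cost. We show that in such a region energy can be moved freely, both along the axis and across it, and only one global energy inequality remains. We satisfy it with a tube of fluid which moves like a whip, under the tension of a very thin vortex placed on its axis.

The second is the passage from the vortex to a solution. Since $(-\Delta)^\alpha$ is nonlocal, we do not try to match exact solutions near the axis and at infinity. Our stress is nonzero for all $r>0$, and we cut it off at distances which are small powers of the scale. Near the axis this is harmless because $\alpha>1$. For the same reason the pulses are only weakly nonlinear. They act one at a time, and their fluctuations are removed by a time integration, as in the work of Cheskidov and Luo \cite{CL}. No moment conditions are needed.

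\subsection{Plan of the paper}
In Section \ref{s:profiles} we define admissible profiles and reduce Theorem \ref{t:main} to two statements, Theorem \ref{t:profile} and Theorem \ref{t:realize}. The first is proved in Sections \ref{s:tube} and \ref{s:relax}. The proof of the second occupies the rest of the paper:
\begin{itemize}
\item Section \ref{s:mean} contains the estimates for the axisymmetric part of the flow;
\item Section \ref{s:pulses} constructs the pulses;
\item Section \ref{s:final} solves the equations, up to a small error, on one range of scales and then glues the ranges together.
\end{itemize}

\section{Admissible profiles}\label{s:profiles}

\subsection{Similarity variables}
From now on the singular time is $t=0$ and $\tau=-t$. We write $x=(x',z)$, use cylindrical coordinates $(r,\theta,z)$ and set $X=r^2/2$. Components of vectors are denoted by superscripts and derivatives by subscripts. We fix an even cutoff $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and the exponents
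\[
b=\tfrac25,\qquad a\in\big(\tfrac25,\tfrac12\big),\qquad \kappa=\frac{1-a-b}{2a}\in\big(\tfrac1{10},\tfrac14\big),\qquad\beta=1+2\kappa,\qquad\mu=\tfrac18 .
\]
For $t\le0$ and $(z,t)\ne(0,0)$ define $\rho>0$, $\zeta\in[-1,1]$ and $y\ge 0$ by
\[
\tau=\rho(1-\zeta^2),\qquad z=\rho^b\zeta,\qquad X=\rho^{2a}y .
\]
Then $\rho$ is a smooth function of $(z,t)$, comparable to $\tau+|z|^{1/b}$, and
\begin{equation}\label{e:rho}
\rho_\tau=\big(1-(1-2b)\zeta^2\big)^{-1},\qquad\rho_{\tau\tau}\le0,\qquad0\le bz\rho_z\le\rho .
\end{equation}

Let $\cS^d$ be the set of functions $\rho^dg(y,\zeta,\log\rho)$ with $g$ smooth on $[0,\infty)\times[-1,1]\times\RR/\mathbb Z$. Such a function is \emph{homogeneous} if $g$ does not depend on $\log\rho$. In Sections \ref{s:profiles}--\ref{s:relax}, bounds by constants, the symbols $O$ and $o$, convergence and compactness of supports all refer to $g$. The derivatives $\partial_X,\partial_z,\partial_t$ lower the degree $d$ by $2a$, $b$, $1$. If $h\in\cS^d$ does not depend on $X$, $d<-b$ and $\int_\RR h\,dz=0$ for all $t<0$, then $\int_z^\infty h=-\int_{-\infty}^zh$ belongs to $\cS^{d+b}$.

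\subsection{Slender vortices and their stress}
\begin{definition}
A \emph{profile} is a pair $\Omega\in\cS^{b-1-a}$, $W\in\cS^{b-1}$ with $\Omega>0$ and $\Omega_X<0$ such that, for large $y$ and some constant $c>0$,
\begin{equation}\label{e:tail}
W=0,\qquad\Gamma:=2X\Omega=cX^{-\kappa}\big(1+y^{-\mu}+O(y^{-1})\big).
\end{equation}
The bound on the remainder is required also for its derivatives of all orders with respect to $y\partial_y,\partial_\zeta,\partial_{\log\rho}$. The velocity of the profile is $u_P=r\Omega e_\theta+We_z$.
\end{definition}

Set $\Pi=-\int_X^\infty\Omega^2\,dX$, $U=-\int_0^XW_z\,dX$ and $D_t=\partial_t+W\partial_z+U\partial_X$. These are the pressure, $r$ times the radial velocity, and the material derivative in the slender approximation. We define the fluxes $F$ and $G$, vanishing on the axis, by
\begin{equation}\label{e:FG}
D_t\Gamma+F_X=0,\qquad D_tW+\Pi_z+G_X=0 .
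\end{equation}
Equivalently, with integrals in $dX$,
\begin{equation}\label{e:FG2}
\begin{aligned}
F&=-\partial_t\int_0^X\Gamma-\partial_z\int_0^XW\Gamma-U\Gamma,\\
G&=-\partial_t\int_0^XW-\partial_z\int_0^X(W^2-X\Omega^2)-X\Pi_z-UW .
\end{aligned}
\end{equation}
The \emph{stress}, the \emph{shear} and the \emph{dissipation} are
\[
T=\frac F{r^2}e_\theta+\frac Gre_z,\qquad S=r\Omega_re_\theta+W_re_z,\qquad\cD=-T\cdot S=-F\Omega_X-GW_X .
\]
Multiplying \eqref{e:FG} by $\Omega$ and $W$ we find, for $\en=X\Omega^2+\frac12W^2$,
\begin{equation}\label{e:energy}
\en_t+\big((\en+\Pi)W\big)_z+\big((\en+\Pi)U+F\Omega+GW\big)_X=-\cD .
\end{equation}

\begin{remark}\label{r:cont}
Written in the variables $(y,\zeta,\log\rho)$, the formulas \eqref{e:FG2} contain no $y$-derivative of $\Omega$ or $W$. Consider a perturbation which is supported in a fixed compact set and is $o(1)$ together with its first derivatives in $\zeta$ and $\log\rho$. It changes $F$ and $G$ by $o(1)$, uniformly in $y$. If the compact set does not meet the axis, then near the axis $F$ is unchanged and $G/X$ changes by $o(1)$.
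\end{remark}

\subsection{The cone condition}
Let $\varphi\in[0,\pi]$ be the angle between $S$ and $-T$, and set
\[
\gamma=\frac{-2\Omega S^\theta}{|S|^2}=\frac{-2\Omega\Omega_X}{2X\Omega_X^2+W_X^2}\in(0,\infty].
\]

\begin{definition}\label{d:adm}
At a given point a profile is
\begin{itemize}
\item \emph{stable} if $\gamma>1$, that is, if $W_X^2<-\Omega_X\Gamma_X$;
\item \emph{relaxed} if $\cD>0$ and $\sin^2\varphi<\gamma$;
\item \emph{admissible} if it is relaxed and $\gamma<1$.
\end{itemize}
On the axis $\cD>0$ means $\cD/X>0$. In that case $S/r$ and $-T/r$ have nonzero limits with the same direction, and $\varphi=O(\sqrt y)$. A profile is admissible if it is so at every point.
\end{definition}

Pointwise admissibility is the cone condition of \cite{OAI}, in the form given in \cite{LR1}. For fixed $X$, the triples $(\Omega,\Omega_X,W_X)$ with $\Omega_X<0$ and $W_X^2<-\Omega_X\Gamma_X$ form a convex cone. In particular sums and convex combinations of stable triples are stable. A stable point is relaxed as soon as $\cD>0$.

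\begin{remark}\label{r:far}
By \eqref{e:tail} and \eqref{e:FG}, for large $y$ we have
\[
F=\rho^{3a+b-2}\big(c'\rho_\tau y^{1-\kappa-\mu}+O(1)\big),\quad c'>0,\qquad G=O(1).
\]
Since $1-\kappa-\mu>\frac58$, we get $\varphi\to0$, while $\gamma\to(1+\kappa)^{-1}$. So every profile is admissible for large $y$, and it remains so under bounded changes of $F$ and $G$.

By compactness, an admissible profile satisfies, with $\bar r=r+\rho^a$ and some $c>0$,
\begin{equation}\label{e:unif}
\begin{gathered}
\sin^2\varphi+c\le\gamma\le1-c,\qquad\Omega\sim\bar r^{-\beta-1},\qquad |W|\lesssim \bar r^{-\beta},\\
|S^\theta|\sim r^2\bar r^{-\beta-3},\qquad|S|\sim r\bar r^{-\beta-2},\qquad|T|\sim r\rho^{2a\mu-1}\bar r^{-\beta-2\mu}.
\end{gathered}
\end{equation}
The upper bounds for $\Omega,W,S^\theta,S,T$ are preserved by $r\partial_r$, $\rho^b\partial_z$ and $\rho\partial_t$.
\end{remark}

\subsection{Statements of the two main steps}

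\begin{theorem}\label{t:profile}
For every $a\in(\frac25,\frac12)$ there is an admissible profile.
\end{theorem}

\begin{theorem}\label{t:realize}
For every $\alpha\in(1,\frac54)$ there is $a\in(\frac25,\frac12)$ with the following property. Given an admissible profile, there are $q_0\in(0,1)$ and a divergence-free $u\in C^\infty([-q_0,0);H^\infty)$ such that
\[
\|u(\cdot,t)-u_P(\cdot,t)\|_{L^\infty}=o(\tau^{-3/5})\qquad\text{as }\tau\to0 ,
\]
and such that the Leray projection $f$ of $\partial_tu+(u\cdot\nabla)u+(-\Delta)^\alpha u$ satisfies $\|\partial_t^jf(\cdot,t)\|_{H^k}=O(\tau^K)$ for all $j,k,K$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
Multiply $u$ by a function of time which vanishes near $-q_0$ and equals $1$ near $0$. Extend $u$ by zero to earlier times, extend the resulting force by zero to $t\ge0$, and translate time by $1$. By \eqref{e:unif} we have $|u_P|\le C\tau^{-3/5}$ everywhere and $|u_P|\ge c\tau^{-3/5}$ at $r=\tau^a$, $z=0$.
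\end{proof}

\section{A collapsing tube}\label{s:tube}

In this section we construct a profile whose dissipation, in the stable region, is positive only on average.

\begin{propos}\label{p:weak}
There is a profile with $W_X<0$ and $\cD/X>0$ on the axis and with the following property. For each $(z,t)$ there is $B>0$ such that the profile is stable for $X\le B$, it is relaxed for $X\ge B$, and $\int_0^B\cD\,dX>0$.
\end{propos}

The stable region will essentially be a material tube $\{X\le A(z,t)\}$. If $Q=\int_0^AW$ and $A_t+Q_z=0$, then $U=A_t+WA_z$ at $X=A$, and \eqref{e:FG}, \eqref{e:energy} give
\begin{align}
F(A)&=-\partial_t\int_0^A\Gamma-\partial_z\int_0^AW\Gamma,\label{e:FA}\\
G(A)&=-Q_t-\partial_z\int_0^A(W^2-X\Omega^2)-A\,\partial_z\big(\Pi(A)\big),\label{e:GA}\\
\int_0^A\cD&=-\partial_t\int_0^A\en-\partial_z\int_0^A(\en+\Pi)W-\big(\Pi A_t+F\Omega+GW\big)\big|_{X=A}.\label{e:DA}
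\end{align}
By \eqref{e:GA} the swirl energy $\int X\Omega^2$ acts as a tension. We first prescribe the motion of the tube and supply the tension it needs by a fictitious string on the axis. We then replace the string with a thin vortex.

\subsection{The motion of the tube}
Fix a smooth, even, convex, positive function $k$ with $k(s)=|s|$ for $|s|\ge1$. For $\eta>0$ define $\varrho_\eta\in\cS^1$ by $\varrho_\eta^b=\eta\tau^bk(z/\eta\tau^b)$. It is positive and nondecreasing in $\tau$ and in $|z|$, and it equals $|z|^{1/b}$ when $|z|\ge\eta\tau^b$.

\begin{lemma}\label{l:motion}
There is a homogeneous $m(z,t)\in\cS^{2a+b}$, odd in $z$, such that $A:=m_z$, $Q:=-m_t$ and $\Theta:=\int_z^\infty m_{tt}\,dz$ satisfy
\[
A>0,\qquad\Theta>0,\qquad\int_\RR\partial_t\Big(\Theta+\frac{3Q^2}{2A}\Big)dz<0\quad\text{for }t<0 .
\]
\end{lemma}

\begin{proof}
Take $m=z(\varrho_1^{2a}-\eps\rho^{2a})$ and let first $\eps=0$. Then $A\ge\varrho_1^{2a}$. The function $Q$ is nonnegative for $z\ge0$, vanishes for $|z|\ge\tau^b$ and is not identically zero. The function $P=\int_z^\infty Q$ is homogeneous of degree $2a+2b-1>0$. Hence, for $z\ge0$,
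\[
\tau\Theta=\tau P_\tau=(2a+2b-1)P+bzQ\ge0 ,
\]
and $\Theta$ is even. It follows that $\int(\Theta+3Q^2/2A)\,dz=c\,\tau^{2a+3b-2}$ with $c>0$. This decreases in $t$ because $a>\frac25$.

The first and the third inequality persist for small $\eps>0$, since the integrand in the third has degree $2a+2b-3<-b$. Finally $\Theta$ is linear in $m$ and, by \eqref{e:rho},
\[
\partial_t^2(-z\rho^{2a})=2az\rho^{2a-2}\big((1-2a)\rho_\tau^2-\rho\rho_{\tau\tau}\big)>0\qquad\text{for }z>0 .
\]
So $\Theta>0$ when $\eps>0$.
\end{proof}

\subsection{The tube with a string}

\begin{lemma}\label{l:string}
There are constants $c,C>0$, a positive function $\cE(z,t)\in\cS^{2a+2b-2}$ and, for every small $h>0$, a profile with $\int_0^AW=Q$, such that the following holds when $G$ is replaced by $G+\cE_z$ in the definitions of $T$ and $\cD$.
\begin{itemize}
\item[(a)] For each $(z,t)$ there is $B\in[A,A+h\rho^{2a}]$ such that the profile is stable on $[0,B]$ and relaxed on $[B,\infty)$, and $|\cD|\le C$ on $[A,B]$.
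\item[(b)] The function
\[
\mathcal P:=-\partial_t\Big(\cE+\int_0^A\en\Big)-\partial_z\int_0^A(\en+\Pi)W-\big(\Pi A_t+F\Omega+(G+\cE_z)W\big)\big|_{X=A}
\]
satisfies $\int_\RR\mathcal P\,dz=c_h\int_\RR\rho^{2a+2b-3}dz$ for a constant $c_h\ge c$.
\end{itemize}
\end{lemma}

\begin{proof}
We use three small parameters, chosen in the order $\eta$, $\lambda$, $h$. All functions are homogeneous, $\Gamma$ is even in $z$ and $W$ is odd. In the first three steps the profile jumps across $X=A$. Since this surface is material, the functions \eqref{e:FG2} are continuous across it.

\medskip
\noindent{\bf Step 1: the exterior.} Let $Y=X-A$ and let $\Sigma$ be a constant multiple of $\varrho_\eta^{2a}$ with $\Sigma\ge A$. For $Y>0$ we set $W=0$ and $\Gamma=\lambda\Gamma_o$, where
\[
\Gamma_o(Y,z,t)=\frac{Y+\Sigma}{(Y+4\Sigma)^{1+\kappa}}\Big(1+\frac{\rho^{2a\mu}}{(Y+4\Sigma)^\mu}\Big).
\]
Then \eqref{e:tail} holds. We have $\partial_Y\log\Gamma_o<(Y+\Sigma)^{-1}\le X^{-1}$, so $\Omega_X<0$. Moreover $\partial_Y\Gamma_o>0$ at $Y=0$. Hence the exterior is stable in a sleeve $0\le Y\le Y_1\rho^{2a}$, with $Y_1>0$ independent of $\lambda$.

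Let $M(Y,z,t)=\int_0^Y\Gamma_o$. In the exterior $U=A_t$, so that $D_tY=0$ and
\begin{equation}\label{e:Fout}
F=F(A)+\lambda M_\tau ,
\end{equation}
the derivative being taken at fixed $Y$. We have $M_\tau>0$ if $Y>0$ and $|z|\ge\eta\tau^b$, because $\Sigma_\tau=0$ there. We also have $M_\tau\ge cy^{5/8}$ for large $y$. So there is an even $f_1(z,t)\ge0$ in $\cS^{3a+b-2}$, supported in $\{|z|\le2\eta\tau^b\}$, such that
\begin{equation}\label{e:f1}
f_1+M_\tau>0\qquad\text{for all }Y>0 .
\end{equation}

\noindent{\bf Step 2: the interior.} Let $s=X/A$ and $\psi_0(s)=\frac67s(3-s)$. Thus $\int_0^1\psi_0=1$, and on $[0,1]$ we have $\psi_0'>0$ and $(\psi_0/s)'<0$. Fix smooth $\psi_1,\psi_2$ with zero mean on $[0,1]$ and with
\[
\psi_1(1)=1,\quad\int_0^1\psi_0\psi_1=0,\qquad\psi_2(1)=0,\quad\int_0^1\psi_0\psi_2=1 .
\]
For $s<1$ we set
\[
\Gamma=j\psi_0(s),\qquad W=\frac QA\Big(1-\chi\Big(\frac z{2\eta\tau^b}\Big)\psi_1(s)\Big)+\frac H{Aj}\psi_2(s),
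\]
where $j$ and $H$ are functions of $(z,t)$. Then $\int_0^AW=Q$, the inner trace $W(A-)$ vanishes on the support of $f_1$, and \eqref{e:FA} reads
\[
F(A)=g-H_z,\qquad g:=-(Aj)_t-(Qj)_z .
\]
Let $\kappa'=\frac{1-a-b}{2a+b}\in(0,1)$. Let $J_\vartheta$ be a smooth family of smooth, even, positive functions, defined for small $\vartheta$, with $J_\vartheta(\xi)=|\xi|^{-\kappa'}$ for $|\xi|\ge1$ and $\int_\RR(J_\vartheta-|\xi|^{-\kappa'})\,d\xi=\vartheta$. We take
\[
j=\sqrt\eta\,\tau^{a+b-1}J_\vartheta\Big(\frac m{\eta\tau^{2a+b}}\Big).
\]
Now $g/A$ is the $\tau$-derivative of $j$ at fixed $m$, and $j$ is a function of $m$ alone when $|m|\ge\eta\tau^{2a+b}$. Hence $g=O(\sqrt\eta)$ is supported in $\{|z|\le C\eta\tau^b\}$ and
\[
\int g\,dz=(3a+2b-1)\,\vartheta\,\eta^{3/2}\tau^{3a+2b-2}.
\]
We choose $\vartheta$, proportional to $\lambda$, so that $\int(g-\lambda f_1)\,dz=0$, and we set
\[
H=\int_{-\infty}^z(g-\lambda f_1)\,dz-\lambda^2z\rho^{3a+b-2}.
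\]
This gives
\begin{equation}\label{e:FA2}
F(A)=\lambda f_1+\lambda^2f_2,\qquad f_2:=\partial_z(z\rho^{3a+b-2})>0 .
\end{equation}
The last inequality follows from \eqref{e:rho} and $3a+2b>2$.

The interior depends smoothly on $\lambda$, up to $\lambda=0$. For $\lambda=0$ we have $j=O(\sqrt\eta)$. The function $W-Q/A$ is $O(\eta)$ together with its $X$-derivative, and it is supported in $\{|z|\le C\eta\tau^b\}$, where $-\Omega_X\Gamma_X\ge c\eta$. We can therefore fix $\eta$ so small that, for $\lambda=0$ and hence for small $\lambda$, the interior is stable and
\begin{equation}\label{e:Epos}
\Theta+\int_0^A(W^2-X\Omega^2)>0 .
\end{equation}

\noindent{\bf Step 3: the tension.} Let $\bd$ be the unit vector in the direction of the jump $u_P(A+)-u_P(A-)$. For small $\lambda$ we have $\bd^\theta<0$. The modified stress at $X=A$ is a positive multiple of $-\bd$ provided
\[
G(A)+\cE_z=G_*:=\frac{F(A)\,W(A-)}{\Gamma(A-)-\Gamma(A+)} .
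\]
Here $G_*=O(\lambda^2)$, because $f_1W(A-)=0$, and also $\Pi(A)=O(\lambda^2)$. By \eqref{e:GA} the identity holds with
\[
\cE=\Theta+\int_0^A(W^2-X\Omega^2)-\int_z^\infty\big(G_*+A\,\partial_z(\Pi(A))\big)\,dz .
\]
The last integrand is odd in $z$, so $\cE\in\cS^{2a+2b-2}$. By \eqref{e:Epos}, $\cE>0$ for small $\lambda$. For $\lambda=0$ the boundary terms in $\mathcal P$ vanish and
\[
\cE+\int_0^A\en=\Theta+\frac{3Q^2}{2A}+\frac32\int_0^A\Big(W-\frac QA\Big)^2 .
\]
The last term has compact support in $z$, and its integral is a nonnegative multiple of $\tau^{2a+3b-2}$. The flux $\int_0^A(\en+\Pi)W$ has negative degree, so it vanishes as $|z|\to\infty$. By Lemma \ref{l:motion} we get $\int\mathcal P\,dz>0$ for $\lambda=0$, and hence for small $\lambda$.

In the exterior, \eqref{e:Fout}, \eqref{e:f1} and \eqref{e:FA2} give $F>0$, so $\cD=-F\Omega_X>0$. The sleeve is therefore relaxed. Outside the sleeve $F\ge c\lambda y^{5/8}$ and $G+\cE_z=O(\lambda^2)$. Thus $\varphi=O(\lambda)$ there, while $\gamma$ is bounded below independently of $\lambda$. We fix $\lambda$ so small that the whole exterior is relaxed.

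\medskip
\noindent{\bf Step 4: smoothing the jump.} Let $\xi=(X-A)/h\rho^{2a}$. Let $\psi$ be a smooth step from $0$, for $\xi\le0$, to $1$, for $\xi\ge1$, with $\psi'$ strictly increasing on $[0,\frac12]$ and strictly decreasing on $[\frac12,1]$. In the layer $0\le\xi\le1$ we replace $(\Omega,W)$ by the convex combination, with weights $1-\psi$ and $\psi$, of the interior and the exterior formulas.

In the layer $\int_0^XW=Q+h\rho^{2a}\int_0^\xi W\,d\xi$. Hence $U=A_t+WA_z+O(h)$ and $D_t\xi=O(1)$. By \eqref{e:FG}, $F_X$ and $G_X$ are bounded there. Consequently the smoothing changes $F$, $G$ and $\mathcal P$ by $O(h)$, uniformly. So (b) holds, and the profile is still relaxed beyond the layer.

In the layer we extend $\bd$ as the direction of the difference of the two formulas. Then
\[
S=S^\circ+\sigma\bd,\qquad -T/|T|=\bd+O(h),\qquad 0\le\sigma\le C/h .
\]
Here $S^\circ$ is the convex combination of the two shears and, for fixed $(z,t)$, $\sigma$ is a positive multiple of $h^{-1}\psi'(\xi)(1+O(h))$. By the convexity of the stable cone, $|S^\circ|^2<-2\Omega S^{\circ\theta}$. Since $\bd^\theta\le-c$, it follows that
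\begin{equation}\label{e:layer}
|S^\circ|^2+c_0\sigma<-2\Omega S^\theta
\end{equation}
for some $c_0>0$. In particular $\Omega_X<0$. Moreover
\[
|S|^2\sin^2\varphi\le(|S^\circ|+Ch\sigma)^2\le|S^\circ|^2+C'h\sigma ,
\]
so $\sin^2\varphi<\gamma$ in the whole layer.

Let $B$ be the first point of the layer at which $S\cdot\bd\ge c_0/2$. On $[A,B]$ either $\sigma=0$ or $S\cdot\bd\le c_0/2$. Therefore $S$ is bounded there and
\[
|S|^2=|S^\circ|^2+2\sigma\,S\cdot\bd-\sigma^2\le|S^\circ|^2+c_0\sigma .
\]
By \eqref{e:layer} the profile is stable on $[A,B]$, and $\cD$ is bounded.

We finally claim that $S\cdot\bd\ge c(1+\sigma)$ in the rest of the layer, which gives $\cD>0$ and completes the proof of (a). This is clear where $\sigma$ exceeds a large constant. Elsewhere $\psi'=O(h)$, so $\xi$ is close to $0$ or to $1$. Near $1$, $S^\circ$ is close to the exterior shear, a negative multiple of $e_\theta$, and so $S^\circ\cdot\bd\ge c$. Near $0$, $S^\circ\cdot\bd$ is constant and $\sigma$ is increasing, up to errors $o(1)$. Hence $S\cdot\bd\ge c_0/2-o(1)$ for $X\ge B$.
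\end{proof}

\subsection{Proof of Proposition \ref{p:weak}}
Fix $h$ so small that $Ch<c/2$ in Lemma \ref{l:string}. We modify the profile only where $s=X/A<\frac12$, keeping it stable, in such a way that
\begin{itemize}
\item[(i)] for $X\ge A$ the new fluxes are uniformly as close as we like to $(F,G+\cE_z)$;
\item[(ii)] the new $\int_0^A\cD$ is as close as we like to $c_h\rho^{2a+2b-3}$;
\item[(iii)] $W_X<0$ and $\cD/X>0$ on the axis.
\end{itemize}
The inequalities in Definition \ref{d:adm} are strict. Hence (i)--(iii), Remark \ref{r:far} and compactness prove the proposition. Below, the limits of functions of $(z,t)$ hold with all derivatives.

\medskip
\noindent{\bf Step 1: a thin vortex.} For a small $\eps>0$ we add to $\Gamma$ the function
\[
\Gamma_1=2X\Omega_1=\chi(4s)\sqrt{8\eps\cE}\;s\,\big(s+e^{-1/\eps^2}\big)^{\eps-1}.
\]
For $s\le\frac14$ the pair $(\Omega_1,0)$ is stable. For $s\ge\frac14$ it tends to zero in $C^1$ as $\eps\to0$. So stability is preserved. We have $\Gamma_1=O(\sqrt\eps)$ and
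\[
\int_0^AX\Omega_1^2\,dX=2\eps\cE\int_0^1\chi(4s)^2\,s\,\big(s+e^{-1/\eps^2}\big)^{2\eps-2}ds\longrightarrow\cE .
\]
Thus $\int_0^AX\Omega^2$ increases by $\cE+o(1)$, whereas $\int_0^A\Gamma$ and $\int_0^AW\Gamma$ change by $o(1)$. The same is true of
\begin{equation}\label{e:flux}
\int_0^A(X\Omega^2+\Pi)W=\Pi(A)Q+\int_0^A\Omega^2\Big(XW-\int_0^XW\Big),
\end{equation}
because the last bracket is $O(X^2)$. By \eqref{e:FG2} we have (i), and by \eqref{e:DA} we have $\int_0^A\cD\to\mathcal P$.

\medskip
\noindent{\bf Step 2: energy transport along the axis.} By Lemma \ref{l:string}(b) there is $\Phi(z,t)\in\cS^{2a+3b-3}$ with $\mathcal P-\Phi_z=c_h\rho^{2a+2b-3}$. Fix $\psi\in C_c^\infty((1,2))$ with $\int\psi(\xi)\xi^{-2}d\xi=1$. We add to $W$ the function
\[
W_1=\partial_X\Psi,\qquad\Psi=-\frac{\eps^8A\Phi}{4\cE}\,\psi\Big(\frac s{\eps^{10}}\Big).
\]
On its support $\Omega\Gamma_X=4\eps^2\cE X^{-2}(1+o(1))$ and $-\Omega_X\Gamma_X\ge c\eps^{-28}$, while $(\partial_XW_1)^2\le C\eps^{-24}$. So stability is preserved. Since $W_1=O(\eps^{-2})$ on a set of length $O(\eps^{10})$, the integrals of $W\Gamma$, $W^2$ and $W^3$ change by $o(1)$. The integral of $W$ does not change. The quantity \eqref{e:flux} changes by
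\[
\int\Omega^2(X\Psi_X-\Psi)\,dX=-\int\Psi\,\Omega\Gamma_X\,dX=\Phi+o(1).
\]
Hence (i) and (ii) hold for small $\eps$, which we now fix.

\medskip
\noindent{\bf Step 3: the axis.} Let $\Omega_*(\xi)=c_M(1+\xi)^{-1/2}(1+\xi/M)^{-1/2}$, with $c_M$ such that $\int_0^\infty\Omega_*^2=\frac12$. Thus $c_M\sim(\log M)^{-1/2}$ for large $M$. The function $w_*=(-\Omega_*'\,(2\xi\Omega_*)')^{1/2}$ is positive and $\int w_*\ge c\,c_M\log M$. For large $M$ we can therefore find $W_*\in C_c^\infty([0,\infty))$ with
\[
|W_*'|<\tfrac12w_*,\qquad W_*(0)=-1,\qquad W_*'(0)<0 .
\]
Let $W_0(z,t)$ and $\Pi_0(z,t)$ be the present values of $W$ and $\Pi$ on the axis. Set $w=K\rho^{b-1}$, with $K$ so large that $w>|W_0|$ and $w_t>\partial_z\Pi_0$. For a small $s_1>0$ we add to $(\Omega,W)$ the pair
\[
\Omega_2=\chi(4s)\frac w{\sqrt{As_1}}\,\Omega_*\Big(\frac s{s_1}\Big),\qquad W_2=(w+W_0)\,W_*\Big(\frac s{s_1}\Big).
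\]
This pair is stable for $s\le\frac14$ and tends to zero in $C^1$ for $s\ge\frac14$ as $s_1\to0$. So stability is preserved. The changes in $r\Omega$, $W$ and $\Pi$ are bounded and tend to zero for each $s>0$, and so do their $(z,t)$-derivatives at fixed $s$. By \eqref{e:FG2} and \eqref{e:energy}, (i) and (ii) survive.

On the axis we now have $W=-w$ and $\Pi=\Pi_0-\frac12w^2+o(1)$, and $W_X<0$ for small $s_1$. Therefore
\[
\cD/X=W_X\,(W_t+WW_z+\Pi_z)=W_X\,\big(-w_t+\partial_z\Pi_0+o(1)\big)>0 ,
\]
which is (iii). \qed

\section{Relaxation and proof of Theorem \ref{t:profile}}\label{s:relax}

\subsection{Energy transport across the axis}
Fast oscillations in time move the dissipation radially inside the stable region.

\begin{lemma}\label{l:transfer}
Let $(\Omega,W)$ be a profile and let $\Upsilon\in\cS^{2a+2b-3}$ be supported in the interior of a compact set $\mathcal K$ which does not meet the axis. Then there are profiles $(\Omega_n,W_n)$, equal to $(\Omega,W)$ outside $\mathcal K$, which converge uniformly to $(\Omega,W)$ together with their $X$-derivatives and satisfy
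\[
\cD_n\to\cD+\Upsilon_X\quad\text{uniformly on }\mathcal K .
\]
Outside $\mathcal K$ we have $F_n\to F$ and $G_n\to G$ uniformly. Near the axis $F_n=F$ and $G_n/X\to G/X$.
\end{lemma}

\begin{proof}
We split $\Upsilon$ into two parts and treat them in turn. We may thus assume that $\mathcal K$ projects into an arc of the circle of $\log\rho$. It is then enough to work on one compact set of points $(X,z,t)$ and to extend the perturbation by scaling.

Let $k=-W_X/\Omega_X$. Let $g,g_1$ be smooth functions of $(X,z,t,\vartheta)$, supported in $\mathcal K$ and $2\pi$-periodic in $\vartheta$. Evaluating them at $\vartheta=n^2t$, we set
\[
W_n=W+n^{-1}g_X,\qquad\Gamma_n=\Gamma+n^{-1}(kg)_X+n^{-2}(g_1)_X .
\]
By \eqref{e:FG2},
\[
F_n=F-nkg_\vartheta-(g_1)_\vartheta+O(n^{-1}),\qquad G_n=G-ng_\vartheta+O(n^{-1}).
\]
Near the axis only $\Pi_z$ changes. The terms of order $n$ in $\cD_n$ cancel by the choice of $k$, and
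\[
\cD_n=\cD+(g_1)_\vartheta\,\Omega_X+\mathcal Q+O(n^{-1}),\qquad\mathcal Q=g_\vartheta g_{XX}+kg_\vartheta\Big(\frac{(kg)_X}{2X}\Big)_X .
\]
Denoting averages in $\vartheta$ by brackets, we have
\[
\langle\mathcal Q\rangle=\partial_X\Big[\Big(1+\frac{k^2}{2X}\Big)\langle g_\vartheta g_X\rangle\Big].
\]
Take $g=\chi_0\cos(\vartheta+\psi)$, where the cutoff $\chi_0$ equals $1$ on the support of $\Upsilon$ and $(1+k^2/2X)\psi_X=2\Upsilon$. Then $\langle g_\vartheta g_X\rangle=\frac12\chi_0^2\psi_X$, so that $\langle\mathcal Q\rangle=\Upsilon_X$. Finally let $g_1$ be the solution with zero average of $(g_1)_\vartheta\,\Omega_X=\langle\mathcal Q\rangle-\mathcal Q$.
\end{proof}

\subsection{Proof of Theorem \ref{t:profile}}
{\bf Step 1: a profile which is relaxed everywhere.} We start from Proposition \ref{p:weak}. For fixed $(z,t)$ choose a positive function on $(0,B]$ which equals $\cD$ near both ends and has the same integral. It can be written as $\cD+\Upsilon_X$ with $\Upsilon\in C_c^\infty((0,B))$. As a function of $y$, the same $\Upsilon$ is supported in the stable set and satisfies $\cD+\Upsilon_X>0$ for all nearby $(\zeta,\log\rho)$. A partition of unity in $(\zeta,\log\rho)$ gives $\Upsilon\in\cS^{2a+2b-3}$, compactly supported in the stable set and away from the axis, with $\cD+\Upsilon_X>0$ everywhere.

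We apply Lemma \ref{l:transfer} with $\mathcal K$ contained in the stable set. For large $n$ the new profile is stable on $\mathcal K$ and has $\cD_n>0$ there, so it is relaxed. Off the support of $\Upsilon$ the old profile was relaxed. Outside $\mathcal K$ this persists, by compactness and Remark \ref{r:far}.

\medskip
\noindent{\bf Step 2: instability on the axis.} We add to $W$ the function $K\rho^{b-1}\int_y^\infty\chi(y'/\eps)\,dy'$. Since $W_X<0$ on the axis, we get $\gamma<1$ there if $K$ is large. The perturbation is $O(\eps)$ together with its derivatives $X\partial_X$, $\partial_z$, $\partial_t$. By \eqref{e:FG} it changes $F/X^2$ and $G/X$ by $O(\eps)$. So in a neighborhood of the axis which does not depend on $\eps$ we still have $\cD\ge cy$, $\gamma\ge c$ and $\sin^2\varphi\le Cy$. Away from the axis, for small $\eps$, only $F$ and $G$ change, by $o(1)$. Hence the profile is relaxed everywhere, and it is admissible outside a compact interval of values of $y$ in $(0,\infty)$.

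\medskip
\noindent{\bf Step 3: radial oscillations.} We use the fundamental lemma of convex integration in its parametric and relative form, see \cite[2.4.1]{Gromov} and \cite{Spring}.

\smallskip
\emph{Let $\mathcal M$ be a compact manifold with corners, let $\mathcal U\subset\mathcal M\times\RR^2$ be open, and let $S,S':\mathcal M\to\RR^2$ be smooth. Assume that $S'(p)\in\mathcal U_p$, that $S(p)$ lies in the convex hull of the connected component of $\mathcal U_p$ containing $S'(p)$, and that $S=S'$ near a closed set $\mathcal M_0$. Then there is a smooth family of loops $\mathbf S(p,\cdot):\RR/\mathbb Z\to\mathcal U_p$ with average $S(p)$, which are constant for $p$ near $\mathcal M_0$.}
\smallskip

Let $\mathcal M=\{y_0\le y\le y_1\}$, where $y_0>0$ and the profile is admissible for $y\le2y_0$ and for $y\ge y_1/2$. Let $\mathcal M_0=\{y=y_0\}\cup\{y=y_1\}$. We normalize all quantities by powers of $\rho$. Let $\mathcal U_p$ be the set of shears $\tilde S$ which are admissible for the given $\Omega(p)$ and $T(p)$, that is,
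\begin{equation}\label{e:Up}
\tilde S\cdot T<0,\qquad\frac{(\tilde S\cdot T^\perp)^2}{|T|^2}<-2\Omega\tilde S^\theta<|\tilde S|^2 .
\end{equation}
Along a ray from the origin $\varphi$ is constant and $\gamma$ is inversely proportional to $|\tilde S|$. So $\mathcal U_p$ meets each ray of the sector $\{\tilde S\cdot T<0,\ \tilde S^\theta<0\}$ in a nonempty open interval, and it is connected. The vector $S(p)$ lies in this sector. Multiplying it by a suitable positive function, obtained from a partition of unity, we get $S'$.

Consider the line through $S(p)$ parallel to $T^\perp$. On it the second inequality in \eqref{e:Up} defines a bounded open interval containing $S(p)$. Near the two ends of this interval the third inequality holds as well, because $\tilde S\cdot T\ne0$. Thus $S(p)$ is in the convex hull of $\mathcal U_p$, and the lemma applies.

Let $g^\theta,g^z$ be the primitives in $\vartheta$, with zero average, of
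\[
\frac{\mathbf S^\theta(p,\vartheta)-S^\theta(p)}{2y},\qquad\frac{\mathbf S^z(p,\vartheta)-S^z(p)}{\sqrt{2y}} .
\]
We add $n^{-1}g^\theta(p,ny)$ to the normalized $\Omega$ and $n^{-1}g^z(p,ny)$ to the normalized $W$. The new shear is $\mathbf S(p,ny)+O(n^{-1})$. By Remark \ref{r:cont}, $\Omega$, $F$ and $G$ change by $O(n^{-1})$. For large $n$ the profile is admissible everywhere. \qed

\section{Estimates on the axisymmetric flow}\label{s:mean}

\subsection{Parameters and rescaling}
Let $\epsilon>0$ be small, depending only on $\alpha$, and set $a=(1-\epsilon^2)/2\alpha$. By \eqref{e:range}, $a\in(\frac25,\frac12)$ and $a-b$ is bounded below as $\epsilon\to0$. We fix an admissible profile and set $u_B=\chi(|x|)\,u_P$. Given a small time scale $q$, we define
\[
\delta=q^{a-b},\quad N=q^{-\epsilon},\quad\nu=q^{\epsilon^2},\quad R=q^{-\epsilon^3},\quad R_1=q^{-\epsilon^4},\quad L=q^{-\epsilon^5},\quad\eps_0=R^{-\beta-\mu}.
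\]
From now on the positive \emph{exponents} $C$ and $c$ depend only on $\alpha$. In particular they do not depend on $\epsilon$, on the profile, or on the number of derivatives or iterations. Multiplicative constants may depend on everything except $q$. We take $\epsilon$ so small that each of the numbers
\[
L,\quad R_1,\quad R,\quad\nu^{-1},\quad N,\quad\delta^{-1},
\]
raised to any of the finitely many exponents $C$ below, is much smaller than the next one raised to any of the exponents $c$.

We write the physical velocity as $q^{b-1}u(q^{-a}x',q^{-b}z,t/q)$. The left hand side of the equation becomes
\begin{equation}\label{e:resc}
\partial_tu+\delta^{-1}(u\cdot\nabla_\delta)u+\nu\Lambda u+\nabla_\delta p,\qquad\nabla_\delta=(\nabla',\delta\partial_z),\quad\Lambda=(-\nabla_\delta\cdot\nabla_\delta)^\alpha .
\end{equation}
Divergence, curl and the Leray projection $\PP$ now refer to $\nabla_\delta$. The rescaling only translates $\log\rho$ in the profile, so \eqref{e:unif} holds uniformly in $q$. We keep the names $u_P$, $u_B$, $T$.

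Choose $\Delta t\in[\delta N^4,2\delta N^4]$ such that $(1-1/L)/\Delta t$ is an integer. We work on the time interval $I=[-1,-1/L+\Delta t]$. Let
\[
\fr=\big(r^2+\langle z\rangle^{2a/b}\big)^{1/2},\qquad\chi_M=\chi(\fr/M),\qquad\ell(z)=\min\{\langle z\rangle^{a/b},R\}.
\]
On $I$ we have $\rho\ge(2L)^{-1}$ and $\fr/CL\le\bar r\le C\fr$.

\subsection{Norms}
For an axisymmetric field $v$, with $\omega=v^\theta/r$, we set pointwise
\[
[v]=|v|+\ell|\omega|+\ell^3|\omega_X|+\ell^2|v^z_X| .
\]
We denote by $D^J$ the products of the vector fields
\[
L^{-10}r\partial_r,\qquad L^{-10}\partial_z,\qquad\delta N^{-1}\partial_t .
\]
With $|g|_*=\|g\|_{L^\infty}+R^{-1}\|g\|_{L^4}+q\|g\|_{L^2}$ we define
\[
\|v\|_k=\sup_{t\in I}\sum_{|J|+j\le k}\Big(\sup_x\,[D^Jv]+N^{-2j}|\nabla'^jD^Jv|_*\Big).
\]
We write $v=\cO(M)$ if $\|v\|_k\le C_kM$ for every $k$, and $v=\cO_\infty(M)$ if this holds with the $L^4$ and $L^2$ norms omitted. Observe that $[v]\le CR^3\sum_{j\le3}\|\nabla'^jv\|_{L^\infty}$. So the terms $[\,\cdot\,]$ can be ignored whenever a loss $N^C$ is acceptable.

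A \emph{correction} is an axisymmetric field $v$ such that $v$ and $\delta^{1/2}\partial_tv$ are $\cO(\eps_0)$. When a quantity $g(v)$ depends on a correction, the statement $g=\cO(M)$ will always include the following Lipschitz bound:
\begin{equation}\label{e:lip}
v-\tilde v,\ \delta^{1/2}\partial_t(v-\tilde v)=\cO(\lambda\eps_0)\quad\Longrightarrow\quad g(v)-g(\tilde v)=\cO(\lambda M)
\end{equation}
for any $\lambda=\lambda(q)\le1$. All our quantities are obtained from $v$ by linear and bilinear operations, by smooth functions of bounded arguments, and by solving linear differential equations. The bound \eqref{e:lip} is thus proved by the same computation as the bound on $g$.

\subsection{Linear estimates}
For $T=T^\theta e_\theta+T^ze_z$ we set
\[
\Div T=r^{-2}\partial_r(r^2T^\theta)\,e_\theta+r^{-1}\partial_r(rT^z)\,e_z .
\]
We shall use the averaging operators
\[
\cH g=2\int_0^1g(sx',z)\,s\,ds,\qquad\cH'g=\int_0^1\big(s^2g^\theta e_\theta+s\,g^ze_z\big)(sx',z)\,ds .
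\]
They commute with $D^J$ and are bounded in all our norms. Since $\beta<2$, they also preserve pointwise bounds by $\fr^{-\beta}$. If $g^r=0$, then $\Div(r\cH'g)=g$. Moreover
\begin{equation}\label{e:Div}
\Div(\psi T)=\psi\Div T+(r\partial_r\psi)\,\cH'\Div T .
\end{equation}
Finally, $\PP_0v=v^\theta e_\theta+v^ze_z$ is the Leray projection with $\delta=0$ of an axisymmetric field $v$. It is bounded in our norms, because $v^\theta e_\theta$ is the odd part of $v$ under the reflection $x_2\mapsto-x_2$.

\begin{lemma}\label{l:linear}
If $v=\cO(1)$, then $\Lambda v$ and $\PP v$ are $\cO(N^C)$, and $(\PP-\PP_0)v=\cO_\infty(\delta^{1/4}N^C)$.

Let next $v$ solve $\partial_tv+\nu\Lambda v=g$ on $I$, with $v(-1)=v_0$. Then $v$ and $\delta^{1/2}\partial_tv$ are
\begin{itemize}
\item[(a)] $\cO(1)$, if $g$ and $v_0$ are $\cO(1)$;
\item[(b)] $\cO(R^C\nu^{-1}N^{1-\alpha})$, if $v_0=0$ and $g=\Div(\psi(Nr)\tilde T)$, where $\psi$ is a fixed cutoff, constant near $0$, $\tilde T$ is supported in $\{\fr\le2R\}$ and $\Div\tilde T=\cO(1)$;
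\item[(c)] $\cO(\delta^{1/2}N^C)$, if $v_0=0$ and $g=\partial_tY$ with $Y=\cO(\delta)$ and $Y(-1)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Commuting $r\partial_r=x'\cdot\nabla'$ with a Fourier multiplier $m$ produces the multiplier $-\xi'\cdot\nabla_{\xi'}m$. This operation preserves all the properties used below, so we only discuss the estimates without $r\partial_r$.

The symbol $|\xi|^{2\alpha}(1+|\xi|^2)^{-2}$ has an integrable kernel, which gives the bound for $\Lambda$. The bound for $\PP$ follows from Mikhlin's theorem and Sobolev's embedding. The symbol of $\PP-\PP_0$ is $m(\xi',\delta\xi_3)-m(\xi',0)$, with $m$ smooth and homogeneous of degree $0$. On the frequencies $|\xi'|\lesssim\delta^{1/2}$, Bernstein's inequality in $x'$, from $L^4$ to $L^\infty$, gains $\delta^{1/4}$. On the other frequencies we write the symbol as
\[
\delta\xi_3\sum_{i=1,2}\frac{\xi_i}{|\xi'|^2}\int_0^1(\xi_i\partial_3m)(\xi',s\delta\xi_3)\,ds
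\]
and gain $\delta^{1/2}$ in $L^4$, at the cost of one derivative in $z$. Sobolev's embedding concludes the proof of the first statement.

In (a), (b) and (c) the time derivatives are estimated from the equation and from the bound on $\Lambda$. They contribute $\cO(\delta^{1/2}N^C)$, so it is enough to consider space derivatives. The Laplacian of $\RR^2$ acts on $\omega$ and on $v^z_X$ as the radial Laplacian of $\RR^4$, and on $\omega_X$ as that of $\RR^6$. Hence each entry of $[v]$ solves a fractional heat equation in $\RR^n\times\RR$, with $n\in\{2,4,6\}$. The kernel $K$ of $e^{-|\xi|^{2\alpha}}$ satisfies $|\nabla^jK|\le C\langle x\rangle^{-n-1-2\alpha-j}$. So the kernel of $e^{-t\nu\Lambda}$ is bounded in $L^1$, and its mass in $\{|z|\ge1\}$ is $O(\delta)$. The weight $\ell$ varies by a bounded factor on unit intervals and by at most $R$ on $\RR$. This proves (a).

In case (b), by \eqref{e:Div}, $g^z$ and $g^\theta/r$ are bounded and supported in $\{r\le C/N,\ |z|\le CR\}$. The same holds for $N^{-2j}\nabla'^jg$. The $L^4$ and $L^2$ norms are therefore at most $CRN^{-1/2}$. If $g_0$ is a bounded function with this support and $j\le2$, the kernel bounds give
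\[
\|\nabla'^je^{-t\nu\Lambda}g_0\|_{L^\infty}\le C(\nu t)^{-\frac j{2\alpha}}\min\big\{1,N^{-2}(\nu t)^{-\frac1\alpha}\big\}\le C(\nu t)^{-\frac{\alpha+1}{2\alpha}}N^{1-\alpha}.
\]
This is integrable in $t$ because $\alpha>1$. For radial functions $\partial_X$ is controlled by $\nabla'^2$, and (b) follows.

In case (c) we apply (a) to $v-Y$, whose source is $-\nu\Lambda Y$.
\end{proof}

\subsection{The nonlinear term}
For axisymmetric fields let $\cN(u)=\mathcal B(u,u)$, where
\[
\mathcal B(u,v)=u^z\partial_zv-\tfrac12\cH(\partial_zu^z)\,\big(r\partial_rv+v^\theta e_\theta\big)-e_z\,\partial_z\int_r^\infty u^\theta v^\theta\,\frac{dr}r .
\]
If $u$ is divergence-free, then $u^r=-\frac12\delta r\cH(\partial_zu^z)$, and therefore
\begin{equation}\label{e:N}
\delta^{-1}(u\cdot\nabla_\delta)u=\cN(u)+\delta^{-1}\nabla_\delta\int_r^\infty(u^\theta)^2\,\frac{dr}r .
\end{equation}
The equations \eqref{e:FG} say that $\partial_tu_P+\cN(u_P)+\Div T=0$. Given a correction $v$, we set
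\[
\bar u=\PP(u_B+v),\qquad E=\cN(u_B+\PP_0v)-\cN(u_B),\qquad T'=-\chi_{R_1}\,r\cH'E .
\]
The term $E$ loses a derivative and is not small compared with $v$. The next lemma shows that it becomes small after adding the divergence of the stress $T'$.

\begin{lemma}\label{l:nonlinear}
We have
\begin{align}
g_0:=\partial_tu_B+\cN(u_B)+\nu\Lambda u_B+\Div(\chi_R^2T)&=\cO(\eps_0),\label{e:g0}\\
\Div T'&=\cO(L^C\eps_0),\label{e:Tp}\\
E+\Div T'&=\cO(L^CR_1^{-1}\eps_0),\label{e:gain}\\
\cN(\bar u)-\cN(u_B+\PP_0v)&=\cO(\delta^{1/4}N^C).\label{e:leray}
\end{align}
\end{lemma}

\begin{proof}
The pointwise quantities which appear in $\|u_B\|_k$ are at most $C_kL^C\fr^{-\beta}$. Hence the $L^4$ norms are at most $C_kL^C$. The $L^2$ norms are at most $C_kL^Cq^{-7/10}$, since the support has volume $Cq^{-2a-b}$.

We first estimate $\mathcal B(u,v)$ for $u,v=\cO(1)$. In $L^4$ and $L^2$ we may put either factor in $L^\infty$ and use Hardy's inequality, losing $L^{10}$ for the derivative. For Cartesian derivatives of the last term of $\mathcal B$ we use
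\[
\nabla'\int_r^\infty u^\theta v^\theta\,\frac{dr}r=-\frac{u^\theta}r\,v^\theta e_r,\qquad\frac{u^\theta}r=\tfrac12\cH(\partial_1u^2-\partial_2u^1).
\]
The pointwise bounds for the first two terms of $\mathcal B$ follow from the Leibniz rule. Indeed, with $\omega=v^\theta/r$,
\[
\mathcal B^\theta/r=u^z\omega_z-\tfrac12\cH(\partial_zu^z)(r\omega_r+2\omega).
\]
For the last term, Sobolev's inequality in $(\log r,z)$ gives $|v^\theta|\le C\min\{r,1,L^CRr^{-1/2}\}$, and likewise for $u^\theta$. So the integral is $O(\log R)$. Its $X$-derivative is $-u^\theta v^\theta/r^2=O(\ell^{-2})$. Thus $\mathcal B(u,v)=\cO(L^C)$.

If one of the two factors is $u_B$, the pointwise bounds improve to $L^C\fr^{-\beta}$. Putting $u_B$ in $L^4$ or $L^2$, we see that the two Lebesgue terms of the norm improve to $L^CR^{-1}$. By \eqref{e:Div} we get \eqref{e:Tp} and
\[
E+\Div T'=(1-\chi_{R_1})E-(r\partial_r\chi_{R_1})\,\cH'E .
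\]
This is supported in $\{\fr\ge R_1\}$. So it is $\cO\big(L^C(R_1^{-\beta}+R^{-1}+\eps_0)\eps_0\big)$, which proves \eqref{e:gain}.

The field $\bar u-u_B-\PP_0v$ has no swirl and is $\cO_\infty(\delta^{1/4}N^C)$ by Lemma \ref{l:linear}. Putting it in $L^\infty$ in each product, we get \eqref{e:leray}.

In \eqref{e:g0}, the $L^2$ part of the norm of each term is $O(R^Cq^{3/10})$, and $\nu\Lambda u_B=\cO(\nu R^C)$. In the other parts of the norm we can replace $u_B$ with $u_P$, with an error $O(q^c)$, because they differ only where $\fr\ge q^{-a}/C$. What remains is $-\Div((1-\chi_R^2)T)$. By \eqref{e:unif} this is pointwise $O(L^C\fr^{-\beta-2\mu})$, and it is supported in $\{\fr\ge R\}$. Since $\fr\ge|x|$, its $L^4$ norm is $O(L^CR^{3/4-\beta-2\mu})$. All these bounds are smaller than required.
\end{proof}

\section{The pulses}\label{s:pulses}

Let $\Xi=\chi_R\,(1-\chi(Nr))$. This cutoff is supported in $\{r\ge1/N,\ \fr\le2R\}$.

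\begin{propos}\label{p:pulses}
Let $K\in\mathbb N$, let $v$ be a correction and let $q$ be small. There are a smooth, compactly supported, divergence-free field $w$ and axisymmetric fields $Y,Z$ with
\[
Y(-1)=0,\qquad Y=\cO(\delta N^C),\qquad Z=\cO(\delta^c),
\]
such that, up to a gradient and to an error $O(q^K)$ in $L^\infty(I;L^2)$,
\begin{equation}\label{e:w}
(\partial_t+\nu\Lambda)w+\delta^{-1}\big(\bar u\cdot\nabla_\delta w+w\cdot\nabla_\delta\bar u+w\cdot\nabla_\delta w\big)=\Div\big(\Xi^2(T+T')\big)+\partial_tY+Z .
\end{equation}
Moreover $w$ vanishes at $t=-1$ and at $t=-1/L$, we have $|w|\le C\delta^{1/2}N^C$, and the space-time derivatives of $w$ of order $j$ are $O(q^{-C(1+j)})$.
\end{propos}

Recall that the bounds on $Y$ and $Z$ include \eqref{e:lip}.

\begin{proof}
{\bf Step 1: localization.} Take a partition of unity $\sum\chi_\iota^2=1$ made of translates of one function, supported in squares of side $L^{-10}$ in the variables $(\log r,z)$. At most $N$ squares meet the support of $\Xi$, and we discard the others. For functions on a square, $\cO(M)$ will just mean that all the derivatives $D^J$ are $O(M)$. A field supported in a square whose cylindrical components are $\cO(M)$ in this sense is $\cO(N^CM)$ in the sense of Section \ref{s:mean}.

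Divide $I$ into \emph{periods} of length $\Delta t$, and each period into $2N$ equal \emph{slots}. In each period we assign a different slot to each square and each sign $\pm$. The field $w$ will be a sum of pulses, each supported in its own square and slot. Different pulses thus do not interact.

Fix one pulse and let $t_0$ be the middle of its slot. In this proof $\Omega$, $W$ and $S$ denote the angular velocity, the axial velocity and the shear of $\bar u(\cdot,t_0)$. Let $\hat T$ be the average of $T+T'$ over the period. A subscript $c$ denotes the value \emph{for the profile} at the center of the square, at the beginning of the period. We claim that on the square
\begin{equation}\label{e:frozen}
\frac{\Omega-\Omega_c}{\Omega_c},\quad\frac{S^\theta-S_c^\theta}{S_c^\theta},\quad\frac{S-S_c}{|S_c|},\quad\frac{\hat T-T_c}{|T_c|}\quad\text{are }\cO(L^{-9}).
\end{equation}
For the profile itself this follows from \eqref{e:unif}. On the square $r+\ell\sim\fr\le CR$. So the contributions of $v$ to $\Omega$, $S^\theta$ and $S^z$ are at most $CL^{10}\eps_0$ times $\fr^{-1}$, $r^2\fr^{-3}$ and $r\fr^{-2}$, respectively. By \eqref{e:unif} their relative size is $L^{10}\eps_0R^\beta=L^{10}R^{-\mu}$. The contribution of $\PP-\PP_0$ is negligible. Finally $|T'|\le CrL^C\eps_0$ by \eqref{e:Tp}, while $|T|\ge crR_1^{-C}$ on the support of $T'$. This proves \eqref{e:frozen}.

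\medskip
\noindent{\bf Step 2: the phase.} By \eqref{e:unif} we can fix $s_*\ge1$ such that, at all points of the profile and with a uniform margin,
\begin{equation}\label{e:sstar}
\tan\varphi<\frac{s_*}{\sqrt{1+s_*^2}}\sqrt{\frac\gamma{1-\gamma}} .
\end{equation}
Define $\vartheta$ and $k$ by
\[
\vartheta=L^{-3}\frac{|S_c^\theta|}{|S_c|},\qquad\delta\nu k^{2\alpha}(1+s_*^2)^{\alpha+\frac12}=|S_c|\sqrt{\gamma_c(1-\gamma_c)} .
\]
Both $\vartheta$ and $|S_c|$ lie between $N^{-1}R^{-C}$ and $L^C$. So $k=\delta^{-1/2\alpha}$ up to a factor $N^{\pm C}$. Since $\alpha>1$,
\begin{equation}\label{e:small}
k^{-1/2}+\delta^{1/2}k\le\delta^c .
\end{equation}

For constants $m,n$ let
\[
\eta=\frac mre_\theta+ne_z,\qquad\bn=\frac\eta{|\eta|},\qquad\bt=e_r\times\bn,\qquad \mathsf f=2\Omega\,\bn^z=-2\Omega\,\bt^\theta .
\]
We choose $m,n$ so that, at the center, $|\eta|=k$, $S_c\cdot\bt>0$ and $S_c\cdot\bn=\mp\vartheta|S_c|$. We then round $m$ to an integer, which changes $\eta$ by a negligible relative error $O(N/k)$. We have $\bn^z\approx|S_c^\theta|/|S_c|$. So both terms of $S\cdot\bn=S^\theta\bn^\theta+S^z\bn^z$ vary by $\cO(L^{-9}|S_c^\theta|)$ on the square. Hence, up to factors $1+\cO(L^{-1})$,
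\begin{equation}\label{e:geom}
S\cdot\bn=\mp\vartheta|S_c|,\qquad S\cdot\bt=|S_c|,\qquad \mathsf f=\gamma_c|S_c| .
\end{equation}
Define the function $s_0(r,z)=\pm s_*+\cO(L^{-1})$ by
\[
\delta\nu|\eta|^{2\alpha}(1+s_0^2)^{\alpha+\frac12}=\sqrt{\mathsf f\,(S\cdot\bt-\mathsf f)},
\]
and set
\[
\phi=m\theta+\frac{nz}\delta+\int_{r_c}^r|\eta|s_0\,dr-\frac{t-t_0}\delta\,(m\Omega+nW).
\]
We use the fast time $\varsigma=|S_c|(t-t_0)/\delta$ and restrict it to $|\varsigma|\le\varsigma_*:=\sqrt{L/\vartheta}$. Then $|t-t_0|\le\delta N^2$, so we stay inside the slot. Moreover $\vartheta\varsigma_*\le L^{-1}$. Put
\[
s=s_0-\frac{t-t_0}\delta\,S\cdot\bn,\qquad\xi=|\eta|(se_r+\bn).
\]
On the square $\bar u^r=\cO(\delta N^C)$ by incompressibility, and $\bar u(t)-\bar u(t_0)=\cO(\delta^{1/2}N^C)$ because $v$ is a correction. Therefore
\begin{equation}\label{e:phase}
\nabla_\delta\phi=\xi+\cO(\delta kN^C),\qquad\delta\partial_t\phi+\bar u\cdot\nabla_\delta\phi=\cO(\delta^{1/2}kN^C).
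\end{equation}

The growth rate, the damping rate and the envelope of the pulse are
\[
\sigma=\sqrt{\frac{\mathsf f\,(S\cdot\bt-\mathsf f)}{1+s^2}},\qquad\mathsf d=\delta\nu|\xi|^{2\alpha},\qquad P=\exp\Big(\frac1\delta\int_{t_0}^t(\sigma-\mathsf d)\,dt\Big).
\]
By the choice of $s_0$, we have $\sigma=\mathsf d$ at $t=t_0$ on the whole square. By \eqref{e:geom}, $|s|$ increases in $\varsigma$ at a rate close to $\vartheta$. Hence
\begin{equation}\label{e:P}
P=e^{-\vartheta\varsigma^2\mathsf h},\qquad\mathsf h>0,\qquad\mathsf h,\ \mathsf h^{-1}=\cO(1).
\end{equation}
In particular $P=\cO(1)$ and $\log P=\cO(L)$, and $P\le e^{-\sqrt L}$ for $|\varsigma|\ge\varsigma_*/2$.

\medskip
\noindent{\bf Step 3: the amplitude equation.} For $j\in\mathbb Z\setminus\{0\}$, a vector $\ba\perp\xi$ and a scalar $\pi$, let
\[
\mathcal L_j(\ba,\pi)=\delta\partial_t\ba+\ba^rS+2\Omega\,e_z\times\ba+|j|^{2\alpha}\mathsf d\,\ba+\pi\,\xi/k .
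\]
Write $\ba=\frac{\mathsf x}{1+s^2}(e_r-s\bn)+\mathsf y\,\bt$. We take the scalar products of the equation $\mathcal L_j(\ba,\pi)=g$ with $e_r-s\bn$ and with $\bt$. Using $\delta\partial_ts=-S\cdot\bn$, we find
\begin{align*}
\delta\partial_t\mathsf x+\mathsf f\,\mathsf y+|j|^{2\alpha}\mathsf d\,\mathsf x&=g\cdot(e_r-s\bn),\\
\delta\partial_t\mathsf y+\frac{S\cdot\bt-\mathsf f}{1+s^2}\,\mathsf x+|j|^{2\alpha}\mathsf d\,\mathsf y&=g\cdot\bt .
\end{align*}
The component along $\xi$ determines $\pi$. Substitute
\[
(\mathsf x,\mathsf y)=P\big(V_+\,(1,-\sigma/\mathsf f)+V_-\,(1,\sigma/\mathsf f)\big).
\]
The homogeneous system becomes
\[
\partial_\varsigma V=\operatorname{diag}(\lambda_+,\lambda_-)V+\cO(\vartheta)V,\qquad\lambda_\pm=\frac{\pm\sigma-\sigma-(|j|^{2\alpha}-1)\mathsf d}{|S_c|}=\cO(1).
\]
Each $\lambda_\pm$ is either identically zero or bounded above by a negative constant. In both cases the inverse of $\partial_\varsigma-\lambda_\pm$, with zero datum at $-\varsigma_*$, maps $\cO(1)$ to $\cO(\varsigma_*)$. Indeed, in the second case the derivatives of its kernel with respect to $(r,z)$ still decay exponentially. Since $\vartheta\varsigma_*\le L^{-1}$, the term $\cO(\vartheta)V$ is absorbed, by induction on the number of derivatives. We draw two conclusions.
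\begin{itemize}
\item[(A)] For $g=\cO(1)$, the equation $\mathcal L_j(P\ba,P\pi)=Pg$ has a solution $(\ba,\pi)=\cO(N^C)$. It depends linearly on $g$, and locally in $(r,z)$.
\item[(B)] For $|j|=1$ the homogeneous equation has a real solution $(P\ba_0,P\pi_0)$ with $V=(1+s_*^2,0)+\cO(L^{-1})$. With $\bt_c=S_c/|S_c|$ and $\bn_c=\bt_c\times e_r$, it satisfies
\[
\ba_0=e_r\mp s_*\bn_c-\sqrt{(1+s_*^2)(1-\gamma_c)/\gamma_c}\;\bt_c+\cO(L^{-1}).
\]
\end{itemize}

\noindent{\bf Step 4: matching the stress.} Let $\chi_*=\chi(2\varsigma/\varsigma_*)$, and denote by $\ba^{\rm tan}$ the part of $\ba$ orthogonal to $e_r$. The average flux of the solution in (B) is
\begin{align*}
\mathbf F_\pm&:=\frac2{\Delta t}\int\chi_*^2P^2\,\ba_0^r\,\ba_0^{\rm tan}\,dt\\
&\phantom{:}=M_\pm\Big(\mp s_*\bn_c-\sqrt{(1+s_*^2)(1-\gamma_c)/\gamma_c}\;\bt_c+\cO(L^{-1})\Big),
\end{align*}
where $M_\pm=\frac2{\Delta t}\int\chi_*^2P^2dt$. By \eqref{e:P}, $M_\pm$ is a constant in $[N^{-C},1]$ times a positive function which is $\cO(1)$ together with its reciprocal. By \eqref{e:frozen} and \eqref{e:sstar}, $\hat T$ lies uniformly inside the cone spanned by $\mathbf F_+$ and $\mathbf F_-$. Hence
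\begin{equation}\label{e:match}
\hat T=c_+^2\mathbf F_++c_-^2\mathbf F_-,\qquad c_\pm(r,z)>0,\qquad c_\pm=\cO(N^C).
\end{equation}
The leading amplitudes of the pulse are
\[
(\ba_j^{(0)},\pi_j^{(0)})=\Xi\,\chi_\iota\,c_\pm\,(\ba_0,\pi_0)\quad\text{if }|j|=1,
\]
and zero otherwise.

\medskip
\noindent{\bf Step 5: the higher order terms.} We look for the pulse and its pressure in the form
\[
w=\delta^{1/2}\curl\sum_{j\ne0}e^{ij\phi}P\,\frac{i\xi\times\ba_j}{j|\xi|^2},\qquad p=\delta^{-1/2}\sum_{j\ne0}e^{ij\phi}\frac{P\pi_j}{ijk}.
\]
The sums are finite, $(\ba_{-j},\pi_{-j})$ is the conjugate of $(\ba_j,\pi_j)$, and the cylindrical components of the amplitudes do not depend on $\theta$. By \eqref{e:phase}, $w=\delta^{1/2}\sum e^{ij\phi}P(\ba_j+\mathcal C_j\ba_j)$, where $\mathcal C_j$ is a first order operator with coefficients $\cO(N^C/k)$.

For the dissipation we use the asymptotic expansion of a pseudodifferential operator on an oscillating function, see \cite[Chapter VIII]{Taylor}. In the variables $(x',z/\delta)$, for a phase $\psi$ without critical points, it reads
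\[
\Lambda(e^{i\psi}g)(x)\sim e^{i\psi(x)}\sum_J\frac{(\partial^J|\cdot|^{2\alpha})(\nabla\psi(x))}{J!}\,(-i\partial_{\tilde x})^J\Big(g(\tilde x)e^{i(\psi(\tilde x)-\psi(x)-\nabla\psi(x)\cdot(\tilde x-x))}\Big)\Big|_{\tilde x=x}.
\]
We apply it with $\psi=j\phi$. Here $|\nabla\psi|\sim k$, and each further derivative of $\psi$ or $g$ costs at most $N^C$. After a dilation by $N^C$ the large parameter is thus $kN^{-C}$. The term of index $J$ has relative size $(N^C/k)^{|J|/2}$. After sufficiently many terms the remainder is smaller in $L^2(\RR^3)$ than any given power of $q$. The singularity of the symbol at the origin plays no role: by nonstationary phase, the part of $e^{i\psi}g$ with frequency below $ck$ is smaller than every power of $q$. The terms of the expansion are local and commute with rotations about the axis.

Insert the ansatz in the left hand side of \eqref{e:w}, add $\nabla_\delta p$ and multiply by $\delta^{1/2}$. Apart from the remainder just discussed, the coefficient of $e^{ij\phi}$, for $j\ne0$, is
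\begin{equation}\label{e:harm}
\mathcal L_j(P\ba_j,P\pi_j)+P\big(\mathcal R_j(\ba_j,\pi_j)+\mathcal Q_j(\ba,\ba)\big).
\end{equation}
The linear operator $\mathcal R_j$ collects the errors in \eqref{e:phase}, the difference $\bar u(t)-\bar u(t_0)$, the terms containing $\bar u^r$ or $\delta\partial_z$, the terms containing $\mathcal C_j$, the gradient of the pressure amplitude, and the terms of the expansion with $J\ne0$. The bilinear operator $\mathcal Q_j$ comes from $w\cdot\nabla_\delta w$, and its coefficients are $\cO(\delta^{1/2}kN^C)$. By \eqref{e:small} and \eqref{e:P}, both are differential operators in the $D^J$ with coefficients $\cO(\delta^c)$.

Let $\mathcal L^{-1}$ be the solution operator in (A), and iterate
\[
(\ba,\pi)^{(i+1)}=(\ba,\pi)^{(0)}-\mathcal L^{-1}\big(\mathcal R(\ba^{(i)},\pi^{(i)})+\mathcal Q(\ba^{(i)},\ba^{(i)})\big).
\]
The differences of consecutive iterates gain a factor $\delta^cN^C$ at each step. After a number of steps which does not depend on $q$, \eqref{e:harm} is smaller than any given power of $q$. The resulting amplitudes are supported in the square and equal $\ba^{(0)}+\cO(\delta^c)$, with a smaller $c$. We finally multiply $w$ and $p$ by $\chi_*$. By \eqref{e:P} this produces errors of size $O(q^{-C}e^{-\sqrt L})$. The bounds on $w$ in the statement are now clear.

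\medskip
\noindent{\bf Step 6: the mean.} Write $w=\sum e^{ij\phi}w_j$. Each term is divergence-free. So the zero harmonic of the left hand side of \eqref{e:w} is the divergence of the axisymmetric tensor
\[
\mathsf R=\delta^{-1}\sum_jw_j\otimes w_{-j}=\cO(N^C),
\]
in which the phase no longer appears. This divergence equals
\[
\Div\big(\mathsf R^{r\theta}e_\theta+\mathsf R^{rz}e_z\big)+g\,e_r+\delta\,\partial_z\mathsf R\,e_z,\qquad g=\partial_r\mathsf R^{rr}+\frac{\mathsf R^{rr}-\mathsf R^{\theta\theta}}r .
\]
Up to a gradient, $g\,e_r$ equals $\delta e_z\,\partial_z\int_r^\infty g\,dr$. So the last two terms are $\cO(\delta N^C)$, up to a gradient. Summing over the pulses, the first term is $\Div T_0+\cO(\delta^c)$, where
\[
T_0=\sum 2\,\Xi^2\chi_\iota^2c_\pm^2\,\chi_*^2P^2\,\ba_0^r\,\ba_0^{\rm tan}.
\]
We call $Z$ the sum of the small terms. By \eqref{e:match}, $T_0-\Xi^2(T+T')$ has zero average on each period. Hence
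\[
Y=\Div\int_{-1}^t\big(T_0-\Xi^2(T+T')\big)\,dt
\]
is $\cO(\delta N^C)$, and \eqref{e:w} holds.
\end{proof}

\section{Proof of Theorem \ref{t:realize}}\label{s:final}

\subsection{One range of scales}

\begin{propos}\label{p:step}
Let $K\in\mathbb N$ and a sequence $(B_k)$ be given, and let $q$ be small in terms of them. Let $v_0(x)$ be axisymmetric, with $\|v_0\|_k\le B_k\eps_0$ for all $k$. Then there is a correction $v$, with $v(-1)=v_0$, such that $u=\PP(u_B+v)+w$, with $w$ as in Proposition \ref{p:pulses}, satisfies
\[
\sup_{t\in I}\big\|\PP\big(\partial_tu+\delta^{-1}(u\cdot\nabla_\delta)u+\nu\Lambda u\big)\big\|_{L^2}\le Cq^K .
\]
The constants depend on $v_0$ only through $(B_k)$.
\end{propos}

\begin{proof}
Let $\psi=1-(1-\chi)^2$. Since $\chi_R=1$ on the support of $T'$, we have
\[
\Xi^2(T+T')=(1-\psi(Nr))\,(\chi_R^2T+T').
\]
By \eqref{e:N} and \eqref{e:w}, the quantity to be estimated equals, up to $O(q^K)$,
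\[
\PP\big(\partial_tv+\nu\Lambda v+g_0+\Psi(v)\big),
\]
where
\begin{align*}
\Psi(v)={}&\big(E+\Div T'\big)+\big(\cN(\bar u)-\cN(u_B+\PP_0v)\big)+Z\\
&-\Div\big(\psi(Nr)(\chi_R^2T+T')\big)+\partial_tY .
\end{align*}
Let $v^{(0)}$ solve $(\partial_t+\nu\Lambda)v^{(0)}=-g_0$ with datum $v_0$. It is a correction, by \eqref{e:g0} and Lemma \ref{l:linear}(a). Let $\Phi(v)$ solve $(\partial_t+\nu\Lambda)\Phi=-\Psi(v)$ with zero datum.

We apply Lemma \ref{l:linear}(a) to the first three terms of $\Psi$, part (b) to the fourth and part (c) to the last. By Lemma \ref{l:nonlinear} and Proposition \ref{p:pulses}, $\Phi$ and $\delta^{1/2}\partial_t\Phi$ are
\[
\cO\big(L^CR_1^{-1}\eps_0+R^C\nu^{-1}N^{1-\alpha}+\delta^c\big)=\cO\big(R_1^{-1/2}\eps_0\big).
\]
Thus the iterates $v^{(i+1)}=v^{(0)}+\Phi(v^{(i)})$ are corrections. By \eqref{e:lip}, $v^{(i+1)}-v^{(i)}$ and $\delta^{1/2}$ times its time derivative are $\cO(R_1^{-i/2}\eps_0)$. The error left by $v^{(i+1)}$ is
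\[
\Psi(v^{(i+1)})-\Psi(v^{(i)})=\cO\big(R_1^{-i/2}N^C\big).
\]
We stop at an index $i$ which depends only on $K$, $\alpha$ and $\epsilon$.
\end{proof}

\subsection{Passing to the next range}
At the rescaled time $-1/L$ we have $u=\PP(u_B+v)$. The next scale is $q'=q/L$, and we mark its parameters with a prime. Thus $L'=L^{1+\epsilon^5}$, $R'=RL^{\epsilon^3}$ and $N'=NL^\epsilon$. In the new variables $v(\cdot,-1/L)$ becomes
\[
\tilde v(x',z)=L^{b-1}v(L^{-a}x',L^{-b}z,-1/L).
\]
We have $L^{-a}\ell'(z)\le\ell(L^{-b}z)$. So the pointwise terms of the norm gain $L^{b-1}$. The $L^4$ term gains $L^{b-1+(2a+b)/4}$ and the $L^2$ term gains $L^{b-2+(2a+b)/2}$. All three factors are at most $L^{-1/4}$. Hence, for small $q$,
\begin{equation}\label{e:next}
\|\tilde v\|_0'\le CL^{-1/4}\eps_0\le\eps_0' .
\end{equation}

Proposition \ref{p:step} loses derivatives, so we mollify $\tilde v$. We average it over translations in $z$ and over dilations of $x'$, both at scale $L'^{-10}$. We then convolve it in $x'$, at scale $N'^{-2}$, with a radial kernel. The three kernels are smooth, have compact support and integral one, and their moments of orders $1,\dots,M$ vanish. Call $v_0'$ the result. These operations are bounded for $\|\cdot\|_0'$; for the last one we argue in $\RR^4$ and $\RR^6$, as in Lemma \ref{l:linear}. Letting the derivatives fall on the kernels, we get from \eqref{e:next}
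\[
\|v_0'\|_k'\le C(k,M)\,\eps_0' .
\]
On the other hand $v=\cO(\eps_0)$, and $L/L'$ and $N/N'$ are fixed positive powers of $q$. By Taylor's formula,
\begin{equation}\label{e:moll}
\|v_0'-\tilde v\|_{L^2}\le Cq^K
\end{equation}
if $M=M(K)$ is large enough. The important point is that the constants $B_k^{(K)}:=C(k,M(K))$ do not depend on the constants $B_k$ we started with.

\subsection{Gluing}
Let $q_{n+1}=q_n^{1+\epsilon^5}$, with $q_0$ small. We apply Proposition \ref{p:step} at the scale $q_n$ with accuracy $K_n$. The datum is $v_0=0$ if $n=0$, and otherwise it is the field $v_0'$ produced at the previous scale.

We take $K_0=1$ and $K_{n+1}\in\{K_n,K_n+1\}$. The constants at a step with $K_n=K$ then depend only on $K$, through $B^{(K)}$ and $B^{(K-1)}$. We can therefore let $K_n\to\infty$ so slowly that $q_n$ is always as small as required. We can also arrange that the constants in all the estimates involving at most $K_n$ derivatives are smaller than $q_n^{-1}$, and that the constant in $\|v\|_0\le C\eps_0$ is smaller than $\eps_0^{-1/2}$, and similarly for $w$.

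We return to the physical variables. We have divergence-free fields $u_n$, defined on the intervals $[-q_n,-q_{n+1}+q_n^2]$, with projected residuals $f_n$. For each $j$ and all large $n$,
\begin{equation}\label{e:crude}
\sup_t\|\nabla_{x,t}^ju_n\|_{L^2}\le q_n^{-C(1+j)},\qquad\sup_t\|f_n\|_{L^2}\le q_n^{K_n-C}.
\end{equation}
Moreover $\|u_n-u_B\|_{L^\infty}=o(q_n^{b-1})$. By \eqref{e:moll}, $\|u_n-u_{n+1}\|_{L^2}\le q_n^{K_n-C}$ at the time $-q_{n+1}$.

Let $J_n=[-q_{n+1},-q_{n+1}+q_n^{C_1}]$, with $C_1\ge3$ so large that $\|\nabla u_n\|_{L^\infty}\le q_n^{-C_1}$. The energy estimate for $u_n-u_{n+1}$ gives
\[
\sup_{t\in J_n}\|u_n-u_{n+1}\|_{L^2}\le q_n^{K_n-C}.
\]
We interpolate with \eqref{e:crude}. For each $j$ and all large $n$, the space-time derivatives of order $j$ of $f_n$, and of $u_n-u_{n+1}$ on $J_n$, are then bounded in $L^\infty_tL^2_x$ by $q_n^{K_n/2-C(1+j)}$.

On $J_n$ we set $u=\psi_nu_n+(1-\psi_n)u_{n+1}$, where $\psi_n(t)$ is a rescaled smooth step from $1$ to $0$. Between $J_{n-1}$ and $J_n$ we set $u=u_n$. On $J_n$ the projected residual of $u$ is
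\[
\psi_nf_n+(1-\psi_n)f_{n+1}+\psi_n'\,d_n-\psi_n(1-\psi_n)\,\PP\big((d_n\cdot\nabla)d_n\big),\qquad d_n=u_n-u_{n+1}.
\]
On the domain of $u_n$ we have $q_n^2\le\tau\le q_n$, and $K_n\to\infty$. Hence $\|\partial_t^jf\|_{H^k}=O(\tau^K)$ for all $j,k,K$. Finally $\|u-u_B\|_{L^\infty}=o(\tau^{b-1})$, where $b-1=-\frac35$, and $u_B-u_P$ is bounded. This proves Theorem \ref{t:realize}. \qed

\end{document}
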